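# DNF-Refutations of the Weak Bit Pigeonhole Principle Must Be Long

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every DNF-refutation of the binary encoding of the pigeonhole principle with $2n$ pigeons and $n$ holes has size $n^{\Omega(\log n/\log\log n)}$. The terms in the refutation may have any width. This settles a question raised by Dantchev, Galesi, Ghani and Martin, as such a bound was known only for a relativized principle. The bound stays superpolynomial for $n^{1+o(1)}$ pigeons, and for $2n$ pigeons it becomes exponential when terms have width at most $\varepsilon\log^2 n/\log\log n$. The main tool is a switching lemma for $k$-DNFs that holds for every probability $p$ of leaving a variable free, at a cost of $e^{O(pk)}$ in depth when $p\le 1/2$. Our methods do not settle the corresponding question for the unary encoding.

## 1 Introduction

The pigeonhole principle says that $m>n$ pigeons cannot occupy $n$ holes without a collision. When $m\ge 2n$ it is called *weak*. The weak principle is the basic statement of approximate counting, and it replaces exact counting in many arguments of bounded arithmetic.

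It is also a hard case for lower bound methods. The strongest of these simplify a proof by sending almost all pigeons to holes at random, which is impossible if at most half of the pigeons fit. In this paper we overcome this obstacle for proofs whose lines are arbitrary formulas in disjunctive normal form (DNF), when the hole of each pigeon is written in binary.

### 1.1 Background

In the *unary* encoding there is one variable for each pigeon and hole. For $m=n+1$ this formula requires exponential size in resolution [Hak85] and in bounded-depth Frege systems [Ajt88, PBI93, KPW95]. The weak principle is much easier. It has quasipolynomial bounded-depth proofs [PWW88], even proofs whose lines are DNFs with terms of polylogarithmic width [MPW02]. Superpolynomial bounded-depth lower bounds are known up to $m=(1+1/\operatorname{polylog} n)\,n$ [BBP+05].

For $m=2n$, progress has come from bounding the width of terms. In the system $\mathrm{Res}(k)$, lines are DNFs whose terms have at most $k$ literals. Exponential lower bounds were proved for $k=2$ in [ABE02], for $k\le\sqrt{\log n/\log\log n}$ by Segerlind, Buss and Impagliazzo [SBI04], and for $k\le\varepsilon\log n/\log\log n$ by Razborov [Raz15].

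In the *binary* encoding, also called the *bit pigeonhole principle*, each pigeon has $\log n$ variables that name its hole. Dantchev, Galesi, Ghani and Martin [DGGM24] proved $\mathrm{Res}(k)$ lower bounds of $2^{n^{1-\delta}}$ for this encoding, for $k\le(\log n)^{1/2-\varepsilon}$ and any number of pigeons. Terms this narrow cannot express that a pigeon sits in a given hole.

The closest result for unrestricted terms is due to Atserias, Müller and Oliva [AMO15]. They proved that DNF-refutations need size $2^{(\log n)^{3/2-\varepsilon}}$ for a *relativized* principle, in which an unknown set of $2n$ out of $n^2$ pigeons is mapped to $n$ holes. Their argument depends on the fact that most pigeons can be switched off. In their discussion of the binary encoding, the authors of [DGGM24] call a similar bound for the unrelativized principle "a big question that remains wide open."

### 1.2 Our results

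Let $n=2^\ell$, and let $\mathit{BPHP}^m_n$ be the bit pigeonhole principle. Logarithms are to base 2. Throughout the paper we write
$$d=\bigl\lceil \log (16\,\ell\, m/n)\bigr\rceil .$$
Thus $d=\log\log n+O(1)$ when $m=O(n)$.

**Theorem 1.1.** *For all large enough $n$ and all $m>n$, every DNF-refutation of $\mathit{BPHP}^m_n$ has size at least $2^{\ell^2/(2000d)}$. In particular, the size is $n^{\Omega(\log n/\log\log n)}$ for $m=2n$, and it is superpolynomial whenever $m=n^{1+o(1)}$.*

Only a quasipolynomial bound can hold here. The refutations of [MPW02] carry over to the binary encoding by substituting a conjunction of bits for each unary variable and multiplying out. If the width is limited, however, we obtain an exponential bound.

**Theorem 1.2.** *For all large enough $n$, all $m$ with $n<m\le n^{1+1/2000}$, and all $k\le \ell^2/(1000d)$, every $\mathrm{Res}(k)$ refutation of $\mathit{BPHP}^m_n$ has at least $2^{n^{1/8}}$ lines.*

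For $m=2n$ this extends the range of exponential lower bounds from $k\le(\log n)^{1/2-\varepsilon}$ to $k\le\varepsilon\log^2 n/\log\log n$.

Both theorems rest on a new switching argument. For ordinary random restrictions it gives the following statement, which may be of separate interest.

**Theorem 1.3.** *Let $F$ be a $k$-DNF. Let $\rho$ leave each variable free with probability $p\in(0,1)$ and otherwise fix it uniformly, independently for all variables. For every integer $s\ge1$, with probability at least $1-2^{-s}$ the formula $F{\upharpoonright}\rho$ has a decision tree of depth at most*
$$9k^3s\left(\frac{1+3p}{1-p}\right)^{k}.$$

### 1.3 Discussion of proof techniques

In a refutation of size $n^c$, a random restriction falsifies all terms with more than $k=O(c\log n)$ literals. We would then like the remaining DNFs to collapse to shallow decision trees. But at least half of the pigeons must keep some free bits, so a fraction $p=\Omega(1/\log n)$ of all variables stays free. Håstad's switching lemma [Hås87] needs $pk$ to be below a small constant, which fails as soon as $c$ is large. The lemmas of [SBI04, Raz15] allow large $p$, but their depth bounds are at least exponential in $k$, and so exceed $n$. Theorem 1.3 fills the gap, with a cost that is exponential in $pk$ only.

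Its proof is an encoding argument in the style of Razborov [Raz95]. The usual encoding fixes the free variables of every term along a long branch. This loses a factor $e^{O(pk)}$ per term, and for large $pk$ nothing compensates for the loss. We first turn a long branch into a *chain* of $H$ terms with the property that *every* subset of the chain can be encoded. A bad restriction then has $\binom Hs$ different encodings with $s$ terms, which gains a factor $H/s$ per term.

Our decoder looks for the first *satisfied* term. Lovett, Wu and Zhang [LWZ21] used this device, for one term, to bound the expected number of terms that matter after a restriction (see also [Ros21]). The use of chains, and the resulting tail bound for depth, are new as far as we know.

For the pigeonhole principle, we confine each pigeon to a random subcube of dimension about $8d$. The rare pigeons whose subcube is too small are sent to distinct holes. This distribution is stable enough for the encoding argument, and it leaves a pigeonhole principle on an expander. The last step is an adversary argument of the kind used in [BW01, SBI04].

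### 1.4 Outline of this paper

Section 2 contains the preliminaries. In Section 3 we prove Theorem 1.3, which shows the encoding in its simplest form. Section 4 adapts it to pigeons and proves Theorems 1.1 and 1.2. Section 5 lists the problems that remain open.

## 2 Preliminaries

A *term* is a conjunction of literals, and its *width* is the number of literals. A *DNF* is a disjunction of terms, and a *$k$-DNF* is one whose terms have width at most $k$. A clause is a $1$-DNF. A partial assignment *satisfies* a term if it makes all its literals true, and *falsifies* it if it makes one of them false. It satisfies a DNF if it satisfies one of its terms. We fix an order of the terms in every DNF.

A *DNF-refutation* of a CNF formula is a sequence of DNFs that ends with its only empty line. Each line is a clause of the formula, or an axiom $x\vee\bar x$, or follows from earlier lines by one of the rules
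$$\frac{A}{A\vee B}\qquad
\frac{A\vee t\quad B\vee t'}{A\vee B\vee(t\wedge t')}\qquad
\frac{A\vee(t\wedge t')}{A\vee t}\qquad
\frac{A\vee t\quad B\vee\neg t}{A\vee B}.$$
Here $t,t'$ are terms, and $\neg t$ is the clause of the negated literals of $t$. The *size* of a refutation is the total number of terms in its lines. A $\mathrm{Res}(k)$ refutation is one in which all lines are $k$-DNFs.

We use just one property of the rules, called *strong soundness* in [SBI04]: a partial assignment that satisfies all premises also satisfies the conclusion.

We identify holes with strings in $\{0,1\}^\ell$. The formula $\mathit{BPHP}^m_n$ has variables $x_i=(x_{i,1},\dots,x_{i,\ell})$ for each pigeon $i\in[m]$. For all pigeons $i<i'$ and every hole $j$, it contains the clause expressing $\neg(x_i=j\wedge x_{i'}=j)$. Any refutation uses a clause for every hole, since otherwise all pigeons could share that hole. Its size is therefore at least $n$.

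A *$p$-random subcube* of $\{0,1\}^\ell$ is obtained by leaving each coordinate free with probability $p$ and otherwise fixing it uniformly. A given subcube $Q$ has probability
$$\operatorname{wt}(Q)=p^{\dim Q}\Bigl(\frac{1-p}{2}\Bigr)^{\ell-\dim Q}.$$
Fixing one more coordinate divides this probability by
$$q=\frac{2p}{1-p}.$$

We need two standard facts. By Turán's theorem, a graph with $R$ vertices and at most $cR$ edges has an independent set of size at least $R/(2c+1)$. The second fact is the small-set expansion of the cube.

**Fact 2.1.** *If $T\subseteq\{0,1\}^\ell$ has density $\mu$ and $Q$ is a $p$-random subcube, then $\mathrm E\bigl[(|Q\cap T|/|Q|)^2\bigr]\le\mu^{1+p/2}$.*

Indeed, two independent uniform points of $Q$ form a $(1-p)$-correlated pair. By the Small-Set Expansion Theorem [O'D14, Section 9.5], both lie in $T$ with probability at most $\mu^{2/(2-p)}\le\mu^{1+p/2}$.

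## 3 A switching lemma for every probability

In this section we prove Theorem 1.3. Put $\kappa=(1+2q)^k=\bigl((1+3p)/(1-p)\bigr)^k$.

Given $\rho$, let $V(t)$ be the set of variables of the term $t$ that $\rho$ leaves free. We view an assignment $P$ to some free variables as a set of literals, and say that $P$ satisfies $t$ if $\rho\cup P$ does.

A *chain of length $H$* for $\rho$ consists of assignments $K\subseteq P_1$ such that $K$ satisfies no term of $F$ and the following recursion is defined for $a=1,\dots,H$:

- $t_a$ is the first term of $F$ satisfied by $P_a$;
- $P_{a+1}$ is obtained from $P_a$ by removing the literals on $V(t_a)$ that are not in $K$.

Since $K$ does not satisfy $t_a$, at least one literal is removed in step $a$. No later $P_{a'}$ satisfies $t_a$, so the terms $t_1,\dots,t_H$ are distinct. Moreover, a variable not assigned by $K$ lies in at most one set $V(t_a)$.

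**Lemma 3.1.** *For $1\le s\le H$, the probability that $\rho$ has a chain of length $H$ is at most $\kappa^s/\binom Hs$.*

*Proof.* Fix a chain for every $\rho$ that has one. For $I\subseteq[H]$ with $|I|=s$, let $B_I=\bigcup_{a\in I}V(t_a)$. Let $\rho_I$ extend $\rho$ by the values of $P_1$ on $B_I$. Then $\Pr[\rho]=q^{|B_I|}\Pr[\rho_I]$.

The *advice* is an $s\times k$ array, with one row for each $a\in I$ in increasing order and one column for each position in a term. At the first occurrence of a variable of $B_I$, we write *keep* if $K$ assigns it and *release* otherwise. All other entries are blank.

The decoder starts from $\rho_I$ and processes the rows in order. In each row it finds the first term satisfied by its current restriction, and then frees the variables labelled *release*.

When it reaches the row of $a$, its restriction is contained in $\rho\cup P_a$ and satisfies $t_a$. The term it finds is therefore $t_a$. After the last row it frees the variables labelled *keep* and obtains $\rho$. From $\rho$ it knows the chain, and from the terms it has found it knows $I$.

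Hence $(\rho,I)\mapsto(\rho_I,\text{advice})$ is injective. The advice has exactly $|B_I|$ nonblank entries, so
$$\binom Hs\Pr[\rho\text{ has a chain}]\le\sum_{\text{advice}}q^{\#\text{nonblank entries}}=(1+2q)^{ks}. \qquad\square$$

**Lemma 3.2.** *If $\rho$ has no chain of length $H$, then $F{\upharpoonright}\rho$ has a decision tree of depth at most $k^2(2k+1)H$.*

*Proof.* Consider the tree that works in rounds. While no term is satisfied and some term is not falsified, it picks such a term and queries its unassigned variables. Suppose that on some branch the answers $\pi$ from the first $R=k(2k+1)H$ rounds satisfy no term.

Let $\tau_g$ be the set of literals, on variables free under $\rho$, of the term picked in round $g$. Call a literal of $\tau_g$ *deviant* if it is not in $\pi$. Its variable was then queried in round $g$, so each variable is deviant in at most one $\tau_g$.

Join two rounds if a deviant variable of one occurs in the other. This graph has at most $kR$ edges, and hence an independent set of $kH$ rounds. Let $P_1$ be the union of the corresponding sets $\tau_g$, which is consistent, and let $K=P_1\cap\pi$.

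Each step of the recursion removes at most $k$ literals, all of them deviant, and so damages at most $k$ of the chosen sets $\tau_g$. An undamaged one satisfies a term. The recursion therefore runs for $H$ steps, a contradiction. So every branch has at most $R$ rounds, and each round makes at most $k$ queries. $\square$

Theorem 1.3 follows by taking $H=\lceil2\kappa s\rceil\le3\kappa s$ and using $\binom Hs\ge(H/s)^s$.

## 4 Lower bounds for the bit pigeonhole principle

Let us now turn to Theorems 1.1 and 1.2. Until the last proof we assume that $n$ is large and $n<m\le n^{1+1/2000}$, so that $d\le\ell/1000$. We set
$$p=\frac{8d}{\ell},\qquad \Delta=\lfloor n^{1/16}\rfloor,\qquad r=\Bigl\lfloor\frac{\sqrt n}{16}\Bigr\rfloor,\qquad H=\lceil n^{1/4}\rceil,$$
and let $k$ be an integer with $1\le k\le\ell^2/(1000d)$. All $o(1)$ terms are uniform in $m$.

### 4.1 Definition of the restriction

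A *configuration* $C$ consists of a subcube $Q_i$ for each pigeon $i$, together with a *mark* $z_i\in Q_i$ for each pigeon with $\dim Q_i<d$. The marks must be pairwise distinct. We choose $C$ with probability proportional to
$$\operatorname{wt}(C)=\prod_{i\in[m]}\operatorname{wt}(Q_i).$$

Unmarked pigeons are called *live*, and holes that are not marks are called *free*. The restriction $\rho_C$ sets $x_i=z_i$ for each marked pigeon. For each live pigeon it sets the bits that are fixed in $Q_i$.

The bipartite graph $G_C$ joins each live pigeon $i$ to the free holes in $Q_i$. We write $N(X)$ for the set of neighbours of a set $X$ of live pigeons.

**Lemma 4.1.** *With probability $1-o(1)$ the following hold:*

1. *at most $n/16$ pigeons are marked;*
2. *every hole has at most $\Delta$ neighbours in $G_C$;*
3. *$|N(X)|\ge2|X|$ for every set $X$ of at most $2r$ live pigeons.*

*Moreover, for any term with $b$ literals on distinct variables, the probability that item 1 holds and $\rho_C$ does not falsify the term is at most $0.6^b$.*

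*Proof.* For a $p$-random subcube $Q$,
$$\Pr[\dim Q<d]\le2^d\,\mathrm E\bigl[2^{-\dim Q}\bigr]=2^d(1-p/2)^\ell\le2^de^{-4d}\le2^{-4d}.$$
Let $Z=\Pr[\dim Q\ge d]$, so that $Z\ge0.9$. Let $\omega$ be the total weight of the subcubes of dimension less than $d$ that contain a given hole. It does not depend on the hole, and $n\omega\le2^d\Pr[\dim Q<d]\le2^{-3d}$.

*Item 1.* The probability $\gamma_f$ of having exactly $f$ marked pigeons is proportional to
$$\binom mf\, n(n-1)\cdots(n-f+1)\,\omega^fZ^{m-f}.$$
Hence $(f+1)\gamma_{f+1}\le(mn\omega/Z)\gamma_f$. Summing over $f$ shows that the expected number of marked pigeons is at most $2m2^{-3d}=o(n)$. Item 1 follows by Markov's inequality.

For the rest of the proof we condition on a set of at most $n/16$ marked pigeons. Their marks then form a uniformly random injection. The subcubes of the live pigeons are independent of the marks and of each other, and each is a $p$-random subcube conditioned on having dimension at least $d$.

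*The bound for terms.* Suppose that a pigeon owns $b'\ge1$ literals of the term. If it is live, none of them is falsified with probability at most $((1+p)/2)^{b'}/Z\le0.6^{b'}$. If it is marked, this probability is at most $(16/15)2^{-b'}\le0.6^{b'}$, whatever the earlier marks are. Multiplying over the pigeons gives the bound.

*Item 2.* The subcube of a live pigeon contains a given hole with probability at most $(1+p)^\ell/(Zn)\le2e^{8d}/n$. The expected number of such pigeons is at most $2^{13d}\le n^{0.013}$. So there are at least $\Delta$ of them with probability at most $(e\,n^{0.013}/\Delta)^\Delta\le2^{-\Delta}$, and we take a union bound over the holes.

*Item 3.* More than half of a given subcube $Q$ consists of marks with probability at most $2^{|Q|}16^{-|Q|/2}=2^{-|Q|}$. For a live pigeon, $|Q|\ge2^d\ge16\ell$. With probability $1-o(1)$, therefore, at least half of the holes in every live subcube are free. Assume that this is so.

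Suppose that $|X|=x\le2r$ and $|N(X)|<2x$. Build $Y\subseteq X$ greedily. Add a pigeon $i$ whenever at least $|Q_i|/4$ free holes of $Q_i$ lie outside the subcubes already chosen. Then $\sum_{i\in Y}|Q_i|\le4|N(X)|<8x$.

It follows that $T=\bigcup_{i\in Y}Q_i$ has at most $8x\le\sqrt n$ elements, and that $|Y|\le8x/2^d\le x/(2\ell)$. Every $i\in X\setminus Y$ satisfies $|Q_i\cap T|\ge|Q_i|/4$.

We bound the probability that such sets $X$ and $Y$ exist. There are at most $(m+1)^{x/(2\ell)}\le2^x$ choices of $Y$. Fix $Y$ and its subcubes, and suppose that $|T|\le8x$. By Fact 2.1 and Markov's inequality, another live pigeon satisfies $|Q_i\cap T|\ge|Q_i|/4$ with probability at most
$$\frac{16}{Z}\Bigl(\frac{8x}{n}\Bigr)^{1+p/2}\le\frac{256x}{n}\,n^{-p/4}=\frac{256x}{n}\,2^{-2d}.$$
Write $y=x-|Y|\ge x/2$. The probability that $y$ other pigeons all satisfy this is at most
$$\Bigl(\frac{em}{y}\cdot\frac{256x}{n}\,2^{-2d}\Bigr)^{y}\le\Bigl(\frac{6}{\ell^2}\Bigr)^{x/2},$$
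where we used $2^d\ge16\ell m/n$. Finally, $\sum_{x\ge1}2^x(6/\ell^2)^{x/2}=o(1)$. $\square$

### 4.2 Long chains are unlikely

A matching $P$ in $G_C$ extends $\rho_C$ by setting $x_i=j$ for each edge $(i,j)\in P$. We say that $P$ satisfies a term or a DNF if this extension does.

From now on, $V(t)$ denotes the set of pigeons that own a variable of $t$ left free by $\rho_C$. If $P$ satisfies $t$, then $P$ covers $V(t)$, and the edges of $P$ at $V(t)$ already satisfy $t$.

A *chain of length $H$* for $C$ and a $k$-DNF $F$ consists of matchings $K\subseteq P_1$ in $G_C$ such that $K$ does not satisfy $F$ and the following recursion is defined for $a=1,\dots,H$:

- $t_a$ is the first term of $F$ satisfied by $P_a$;
- $P_{a+1}$ is obtained from $P_a$ by removing the edges at $V(t_a)$ that are not in $K$.

As in Section 3, the terms $t_a$ are distinct, and a pigeon not covered by $K$ lies in at most one set $V(t_a)$.

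**Lemma 4.2.** *For every $k$-DNF $F$, the probability that $C$ and $F$ have a chain of length $H$ is $o\bigl(2^{-n^{1/8}}\bigr)$.*

*Proof.* Let $s=\lfloor n^{1/8}\rfloor$, and fix a chain for every configuration that has one.

Let $B$ be a set of variables that are free under $\rho_C$ and belong to pigeons covered by $P_1$. Define $C[B]$ as follows. Shrink the subcubes by fixing the variables in $B$ according to $P_1$. If the subcube of a live pigeon $i$ thereby drops below dimension $d$, mark $i$ with its hole in $P_1$.

The new marks are distinct free holes, because $P_1$ is a matching in $G_C$, and each lies in the shrunken subcube. So $C[B]$ is a configuration, and
$$\operatorname{wt}(C)=q^{|B|}\operatorname{wt}(C[B]).$$

For $I\subseteq[H]$ with $|I|=s$, let $B_I$ be the set of free variables that occur in the terms $t_a$, $a\in I$. We encode $(C,I)$ by $C[B_I]$ and an $s\times k$ advice array as before. The first occurrence of each variable of $B_I$ is labelled *keep* if its pigeon is covered by $K$, and *release* otherwise. All other entries are blank.

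For $a\in I$, let $B_a$ consist of those variables of $B_I$ whose pigeon is covered by $K$ or lies in $V(t_{a'})$ for some $a'\in I$ with $a'\ge a$. We claim that the decoder can hold $C[B_a]$ when it reaches the row of $a$. This is true for the least element of $I$, where $B_a=B_I$.

Every pigeon that owns a variable of $B_a$ is covered by $P_a$, with the same edge as in $P_1$. Hence $\rho_{C[B_a]}$, including the values set by new marks, is contained in the extension of $\rho_C$ by $P_a$. It also satisfies $t_a$. So $t_a$ is the first term of $F$ satisfied by $\rho_{C[B_a]}$, and the decoder finds it.

The decoder now frees the variables labelled *release* in this row and erases any marks on their pigeons. These pigeons lie in no other set $V(t_{a'})$, so they return to their state in $C$. This proves the claim for the next element of $I$.

After the last row, the decoder treats the variables labelled *keep* in the same way. It obtains $C$, and then $I$. The encoding is thus injective, and summing weights gives
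$$\binom Hs\sum_{C\text{ with a chain}}\operatorname{wt}(C)\le(1+2q)^{ks}\sum_{C}\operatorname{wt}(C).$$

Since $2q\le5p=40d/\ell$, we have $(1+2q)^k\le e^{\ell/25}\le n^{1/16}$. The probability of a chain is therefore at most
$$\Bigl(\frac{n^{1/16}s}{H}\Bigr)^s\le n^{-s/16}=o\bigl(2^{-n^{1/8}}\bigr).\qquad\square$$

### 4.3 Deciding lines by small matchings

Fix a configuration that satisfies items 2 and 3 of Lemma 4.1. The next lemma is due to Feldman, Friedman and Pippenger [FFP88]. We include its short proof.

**Lemma 4.3.** *There is a nonempty family $\mathcal M$ of matchings in $G_C$, closed under subsets, with the following property. If $\pi\in\mathcal M$, $|\pi|<r$, and $i$ is a live pigeon not covered by $\pi$, then $\pi\cup\{(i,j)\}\in\mathcal M$ for some hole $j$.*

*Proof.* Define the surplus $\operatorname{sur}_\pi(X)$ as the number of holes in $N(X)$ not covered by $\pi$, minus the number of pigeons in $X$ not covered by $\pi$. Let $\mathcal M$ consist of the matchings $\pi$ with $|\pi|\le r$ and $\operatorname{sur}_\pi(X)\ge0$ whenever $|X|\le2r$. The empty matching belongs to $\mathcal M$, and deleting an edge decreases no surplus.

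Let $\pi$ and $i$ be as in the statement. Call $X$ *critical* if $|X|\le2r$ and $\operatorname{sur}_\pi(X)=0$. By expansion, $\operatorname{sur}_\pi(X)\ge|X|-|\pi|$ for $|X|\le2r$, so critical sets have fewer than $r$ elements. The surplus is submodular, and hence the union of two critical sets is critical.

Let $X^*$ be the union of all critical sets that avoid $i$. Since $\operatorname{sur}_\pi(X^*\cup\{i\})\ge0$, the pigeon $i$ has an uncovered neighbour $j\notin N(X^*)$. Adding $(i,j)$ does not change the surplus of sets that contain $i$, or of critical sets that avoid $i$. It lowers any other surplus by at most one. $\square$

Say that $\pi\in\mathcal M$ *refutes* a DNF $F$ if no member of $\mathcal M$ that contains $\pi$ satisfies $F$.

Let $F^{\le k}$ consist of the terms of $F$ of width at most $k$. Call $F$ *tame* if no matching in $G_C$ satisfies a term of $F$ of width more than $k$, and $C$ and $F^{\le k}$ have no chain of length $H$. Put $h=\lfloor r/4\rfloor$.

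**Lemma 4.4.** *Let $F$ be tame, and let $\pi_0\in\mathcal M$ with $|\pi_0|\le2h$. Then there are matchings $\pi\subseteq\pi_1$ in $\mathcal M$ such that $\pi_0\subseteq\pi_1$, $|\pi_1|\le|\pi_0|+h$, $|\pi|\le h$, and $\pi$ satisfies or refutes $F$.*

*Proof.* Let $R=k\bigl(2k(\Delta+1)+1\bigr)H$. Since $k\le\ell^2$, we have $kR\le n^{5/16}\ell^{O(1)}\le h$.

Start with $\pi=\emptyset$ and $\pi_1=\pi_0$. While $\pi$ neither satisfies nor refutes $F$, and for at most $R$ rounds, do the following in round $g=1,2,\dots$:

1. Choose $\sigma\in\mathcal M$ that contains $\pi$ and satisfies a term $u_g$ of $F$. This term has width at most $k$. Let $\tau_g$ be the set of edges of $\sigma$ at $V(u_g)$.
2. Extend $\pi_1$ within $\mathcal M$ so that it covers $V(u_g)$.
3. Add the edges of $\pi_1$ at $V(u_g)$ to $\pi$.

Each round adds at most $k$ edges to $\pi$ and to $\pi_1$. So Lemma 4.3 applies throughout, and the size bounds hold. It remains to rule out that $R$ rounds are completed and the final $\pi$ does not satisfy $F$. Suppose that this happens.

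Call an edge of $\tau_g$ *deviant* if it is not in the final $\pi$. The pigeon of such an edge was first covered by $\pi$ in round $g$. Hence each pigeon lies on a deviant edge of at most one $\tau_g$. Each hole has at most $\Delta$ neighbours, and so lies on a deviant edge of at most $\Delta$ of the $\tau_g$.

Join two rounds if a deviant edge of one shares an endpoint with an edge of the other. Each $\tau_g$ has at most $k$ edges, so this graph has at most $k(\Delta+1)R$ edges. It therefore has an independent set of $kH$ rounds.

Let $P_1$ be the union of the corresponding sets $\tau_g$. Two edges from different chosen rounds can share an endpoint only if both are in $\pi$, and then they are equal. So $P_1$ is a matching, and each of its deviant edges belongs to exactly one chosen $\tau_g$.

Let $K=P_1\cap\pi$, which does not satisfy $F$. Each step of the chain recursion for $F^{\le k}$ removes at most $k$ edges, all deviant, and so damages at most $k$ of the chosen $\tau_g$. An undamaged $\tau_g$ satisfies $u_g$. The recursion thus runs for $H$ steps, contradicting tameness. $\square$

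**Lemma 4.5.** *No DNF-refutation of $\mathit{BPHP}^m_n$ has only tame lines.*

*Proof.* Suppose that there is such a refutation. We show by induction that no line is refuted by a matching $\pi_0\in\mathcal M$ with $|\pi_0|\le h$. This is a contradiction, because the empty matching refutes the last line.

For a clause of $\mathit{BPHP}^m_n$ about pigeons $i$ and $i'$, extend $\pi_0$ within $\mathcal M$ to cover those of the two that are live. Marks are distinct, and matchings use distinct free holes. So the two pigeons now sit in different holes, and the clause is satisfied. For an axiom $x\vee\bar x$, it is enough to cover the pigeon of $x$ if it is live.

Now let the line be inferred from one or two premises. Starting from $\pi_0$, apply Lemma 4.4 to the premises in turn. We obtain an extension of $\pi_0$ in $\mathcal M$ that contains, for each premise, a matching of size at most $h$ that satisfies or refutes it. By the induction hypothesis, each of these matchings satisfies its premise. By strong soundness the extension satisfies the conclusion, so $\pi_0$ does not refute it. $\square$

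### 4.4 Proof of the size lower bounds

*Proof of Theorem 1.2.* Suppose that a $\mathrm{Res}(k)$ refutation has fewer than $2^{n^{1/8}}$ lines. By Lemmas 4.1 and 4.2 and a union bound, with probability $1-o(1)$ items 2 and 3 hold and no line has a chain of length $H$. All lines are then tame, which contradicts Lemma 4.5. $\square$

*Proof of Theorem 1.1.* If $m>n^{1+1/2000}$, then $d\ge\ell/2000$. The claimed bound is then at most $n$, and so holds trivially.

Otherwise, suppose that a refutation has size $S$ with $n\le S<2^{\ell^2/(2000d)}$, and let $k=\lfloor\ell^2/(1000d)\rfloor$. A term of width more than $k$ has more than $2\log S$ literals. If two of them are complementary, no matching satisfies the term. If not, Lemma 4.1 shows that the probability that item 1 holds and $\rho_C$ does not falsify the term is at most $0.6^{2\log S}\le S^{-1.4}$.

There are at most $S$ terms. So with probability $1-o(1)$, no matching satisfies any term of width more than $k$.

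There are at most $S+1\le2^{n^{1/8}}$ lines $F$. By Lemma 4.2, with probability $1-o(1)$ none of the formulas $F^{\le k}$ has a chain of length $H$. Some configuration therefore satisfies items 2 and 3 and makes all lines tame, which contradicts Lemma 4.5. $\square$

## 5 Concluding remarks

We have shown that the weak bit pigeonhole principle with $2n$ pigeons has no polynomial-size DNF-refutations, and that it stays exponentially hard for terms of width almost $\log^2 n$. Three questions remain.

The first concerns the unary encoding with $2n$ pigeons and terms of unrestricted width, for which we prove no lower bound. There a single term can confine a pigeon to an arbitrary set of holes, whereas a term in the binary encoding can only confine it to a subcube. Our restriction works because a given bit of a pigeon is usually constant on the holes that remain available to it. No choice of available holes achieves this for arbitrary sets.

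The second concerns the number of pigeons. For $m=n^{1+\gamma}$ with constant $\gamma$, Theorem 1.1 gives only $n^{\Omega(1/\gamma)}$. The reason is that at most a fraction $n/m$ of the pigeons can be marked, which forces the subcubes to be large. Does a superpolynomial bound hold for $m=n^2$?

Finally, the factor $\log\log n$ is lost because every live pigeon receives at least $\log n$ holes, so that the marks cannot fill its subcube. A restriction with subcubes of constant dimension might raise the bound to $n^{\Omega(\log n)}$.
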